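\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\newcommand{\aF}{\mathfrak a}
\newcommand{\bF}{\mathfrak b}
\newcommand{\eF}{\mathfrak e}
\newcommand{\SF}{\mathfrak S}
\newcommand{\ab}{\mathbf a}
\newcommand{\nb}{\mathbf n}
\newcommand{\Db}{\mathbf D}
\newcommand{\Gb}{\mathbf G}
\newcommand{\Kb}{\mathbf K}
\newcommand{\Pb}{\mathbf P}
\newcommand{\Sb}{\mathbf S}
\newcommand{\Zb}{\mathbf Z}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Xc}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

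\begin{document}

\title[Steklov eigenvalues in rough domains]{Weyl asymptotics for Poincar\'e--Steklov eigenvalues in a domain with boundary of finite measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give necessary and sufficient conditions for the Weyl asymptotics of Poincar\'e--Steklov eigenvalues in an arbitrary bounded open set whose boundary has finite Hausdorff measure. In dimension three and higher, the formula holds for all weights of the natural class if and only if the Sobolev trace inequality holds.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Poincar\'e--Steklov problem}
Let $\Om\subset\R^{d+1}$, $d\ge1$, be a bounded open set with exterior normal $\nu$. We study the weighted Poincar\'e--Steklov (P-S) problem
\begin{equation}\label{problem}
-\operatorname{div}(\aF\nabla u)+u=0\ \text{ in }\Om,\qquad
\langle\aF\nabla u,\nu\rangle=\la^{-1}\rho u\ \text{ on the boundary},
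\end{equation}
with an elliptic matrix $\aF$ and a real weight $\rho$. For regular data the number of eigenvalues exceeding $\la$ behaves like $W\la^{-d}$ as $\la\to0$, where $W$ is a phase volume. The question is how rough the data may be.

The first result of this kind is due to Sandgren \cite{Sand}, for $C^2$ boundaries. Agranovich \cite{Agr} reached $C^1$ boundaries, as well as Lipschitz ones that are $C^1$ outside a closed null set. In two dimensions, Karpukhin, Lagac\'e and Polterovich \cite{KLP} used conformal maps to treat the Laplacian on finitely connected domains with boundary conformal factor in $L\log L$. This class includes chord-arc domains and slow cusps. Rozenblum \cite{R} proved the formula for Lipschitz domains in every dimension, with coefficients continuous at the boundary and with $\rho\in L_d$ ($\rho\in L\log L$ if $d=1$). To our knowledge this is the most general result available for $d\ge2$. For rougher sets, the Dirichlet-to-Neumann operator was studied by Arendt and ter Elst \cite{AtE} under the sole assumption that the boundary has finite measure. Asymptotic formulas are also known for measures on rectifiable sets lying \emph{inside} a domain, see \cite{RT}.

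In this paper we assume only that the boundary has finite measure, and we determine when the Weyl formula holds. The proof in \cite{R} straightens the boundary, which is impossible here. We use instead two observations. Almost every boundary point sees, along straight segments in $\Om$, almost all of a small inner half-ball. Also, the flux of the fundamental solution is a superposition of such segments. Together they make the single layer potential a parametrix for the problem outside a boundary set of arbitrarily small measure.

\subsection{Setting}
Throughout, $\Om$ is a bounded open set with
\[
\Hc^d(\partial\Om)<\infty ,
\]
where $\Hc^d$ is the Hausdorff measure. Then $\Om$ has finite perimeter \cite[Prop.~3.62]{AFP}. Let $\Si\subset\partial\Om$ be its reduced boundary, $\nu$ the measure-theoretic exterior normal, and $\mu=\Hc^d|_\Si$. For Lipschitz domains, chord-arc domains and the cusps considered below, $\Hc^d(\partial\Om\setminus\Si)=0$, so $\mu$ is the usual surface measure. In general the weight lives on $\Si$, and the rest of $\partial\Om$ (slits, unrectifiable parts) carries the Neumann condition. All functions are real.

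The matrix $\aF$ is symmetric and measurable, with $\kappa\le\aF\le\kappa^{-1}$ for some $\kappa>0$. We assume that for $\mu$-almost every $x$ there is a matrix $\aF_b(x)$ such that
\begin{equation}\label{bv}
\lim_{r\to0}r^{-d-1}\int_{\Om\cap B(x,r)}|\aF(y)-\aF_b(x)|\,dy=0 .
\end{equation}
This is weaker than the continuity at the boundary required in \cite{R}. In particular, $\aF_b$ need only be measurable.

For $u\in H^1(\Om)$, the trace $\g u(x)$ is the approximate limit of $u(y)$ as $y\to x$, $y\in\Om$. It exists for $\mu$-almost every $x$, see Lemma \ref{rays}. Problem \eqref{problem} is understood as the spectral problem for the ratio
\begin{equation}\label{ratio}
\frac{\int_\Si\rho\,(\g u)^2d\mu}{\ab[u]},\qquad
\ab[u]=\int_\Om\big(\langle\aF\nabla u,\nabla u\rangle+u^2\big)dy,\quad u\in H^1(\Om).
\end{equation}
We equip $H^1(\Om)$ with the norm $\ab[u]^{1/2}$. If the ratio with weight $|\rho|$ is bounded, \eqref{ratio} defines a self-adjoint operator $\Sb[\rho]$ in $H^1(\Om)$, and $n_\pm(\la,\rho)$ denotes the number of eigenvalues of $\pm\Sb[\rho]$ above $\la$. This number is infinite if there is essential spectrum above $\la$. If the ratio with weight $|\rho|$ is unbounded, we put $n_\pm=\infty$. The upper limit, lower limit and limit of $\la^dn_\pm(\la,\rho)$ as $\la\to0$ are written $\nb^{\sup}_\pm(\rho)$, $\nb^{\inf}_\pm(\rho)$ and $\nb_\pm(\rho)$. For $\rho\ge0$ we omit the subscript $+$.

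\subsection{Asymptotic formulas. The main results}
For $\xi\perp\nu(x)$ put
\[
\beta(x,\xi)=\big(\langle\aF_b\nu,\nu\rangle\langle\aF_b\xi,\xi\rangle-\langle\aF_b\xi,\nu\rangle^2\big)^{1/2},
\]
and let
\[
W_\pm(\rho)=(2\pi)^{-d}\int_\Si\operatorname{vol}\{\xi\perp\nu(x):\beta(x,\xi)<\rho_\pm(x)\}\,d\mu(x).
\]
The integrand is comparable with $\rho_\pm^d$. The \emph{Weyl formula} is the statement
\begin{equation}\label{weyl}
\nb_\pm(\rho)=W_\pm(\rho)<\infty .
\end{equation}
The only earlier asymptotic result that we use is the following one.

\begin{thm}[Agranovich \cite{Agr}; see also {\cite[Theorem 1.1]{R}}]\label{agr}
Formula \eqref{weyl} holds if $\Om$ is a bounded $C^1$ domain, $\aF$ is continuous in $\overline\Om$, and $\rho\in L_\infty(\Si)$.
\end{thm}

Let $\Xc=L_d(\Si)$ for $d\ge2$ and $\Xc=L\log L(\Si)$ for $d=1$. Our first theorem describes all the sets $\Om$ in our class for which the conclusion of \cite{R} is true.

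\begin{thm}\label{main}
In the setting above, the following are equivalent:
\begin{enumerate}
\item[(i)] the Weyl formula holds for every real $\rho\in\Xc$;
\item[(ii)] $n(\la,\rho)=O(\la^{-d})$ for every nonnegative $\rho\in\Xc$.
\end{enumerate}
If $d\ge2$, they are also equivalent to
\begin{enumerate}
\item[(iii)] $\|\g u\|_{L_{2d/(d-1)}(\Si)}\le C\|u\|_{H^1(\Om)}$ for all $u\in H^1(\Om)$.
\end{enumerate}
\end{thm}

For $d\ge2$, condition (iii) says exactly that \eqref{ratio} is bounded for every $\rho\in L_d(\Si)$. So the formula holds for all these weights as soon as the operator is defined for all of them.

\begin{cor}\label{ext}
Suppose there is a bounded extension operator $H^1(\Om)\to H^1(\R^{d+1})$, and $\mu(B(x,r))\le Cr^d$ for all balls. If $d=1$, suppose also that $\mu(B(x,r))\ge cr$ for $x\in\operatorname{supp}\mu$, $r<1$. Then the Weyl formula holds for every real $\rho\in\Xc$.
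\end{cor}

By Jones's extension theorem \cite{Jones}, this applies in every dimension to chord-arc domains, that is, nontangentially accessible domains with Ahlfors regular boundary. It also applies to bi-Lipschitz images of Lipschitz domains.

For a single weight, such as $\rho=1$, condition (iii) is not necessary. Define the \emph{excess} of a weight $\rho\ge0$ by
\[
\eF(\rho)=\lim_{\e\to0}\ \sup_{\mu(E)<\e}\nb^{\sup}(\rho\one_E)\in[0,\infty].
\]
Theorem \ref{main} will be deduced from the following general result.

\begin{thm}\label{single}
For every $d\ge1$ and every measurable $\rho:\Si\to[0,\infty)$,
\[
\nb^{\inf}(\rho)\ge W(\rho),\qquad \nb^{\sup}(\rho)=W(\rho)+\eF(\rho).
\]
The Weyl formula holds for $\rho$ if and only if $\eF(\rho)=0$. It holds for a weight of variable sign whenever $\eF(|\rho|)=0$.
\end{thm}

Thus the lower Weyl bound is always true. To prove the full formula one needs only an upper estimate on small sets, with no control of constants.

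One might hope that \eqref{weyl} holds for $\rho=1$ whenever the spectrum is discrete. This is false, and for cusps Theorem \ref{single} gives the exact range.

\begin{thm}\label{cusp}
Let $0\le k\le d-1$, $\alpha>1$, and
\[
\Om=\{(z,s,y)\in(0,1)^k\times(0,1)\times\R^{d-k}:\ |y|<s^\alpha\}.
\]
Then $\Sb[1]$ is a compact operator if and only if $\alpha<2$. The Weyl formula holds for $\rho=1$ if and only if $\alpha<2-k/d$.
\end{thm}

For $k=0$ the compactness threshold is due to Nazarov and Taskinen \cite{NT}, and for $d=1$ the Weyl formula for slow cusps is in \cite{KLP}. In Section \ref{sharp} we also show that \eqref{bv} cannot be omitted, and that the planar analogue of (iii) does not imply (i). The Appendix proves an estimate for layer potentials on Lipschitz surfaces that was left open in \cite[Appendix A]{R}.

The proof runs as follows. In Section \ref{geom} we exhaust $\Si$ by compact sets on which the visibility property is uniform. In Section \ref{approx} we show that on such a set the P-S operator differs from an explicit integral operator by a negligible term. That integral operator does not depend on $\Om$, so its asymptotics follows from Theorem \ref{agr}. In Section \ref{orth} we show that such a set does not interact, to leading order, with the rest of the boundary.

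\section{The variational representation}
For a compact operator $\Kb$, let $n(\la,\Kb)$ be the number of its singular values above $\la$. We write $\Kb\in\SF_\theta$ if $n(\la,\Kb)=O(\la^{-\theta})$, and $\Kb\in\SF^0_\theta$ if $n(\la,\Kb)=o(\la^{-\theta})$. We use the bound $n(\la,\Kb)\le\la^{-2}\|\Kb\|_{HS}^2$ in terms of the Hilbert--Schmidt norm, and the Ky Fan inequalities
\begin{align*}
n(\la_1+\la_2,\Kb_1+\Kb_2)&\le n(\la_1,\Kb_1)+n(\la_2,\Kb_2),\\
n(\la_1\la_2,\Kb_1\Kb_2)&\le n(\la_1,\Kb_1)+n(\la_2,\Kb_2).
\end{align*}
They have the following standard consequences \cite[Ch.~11]{BS}. The classes $\SF_\theta$ and $\SF_\theta^0$ are linear. The product of an operator in $\SF_{2d}$ and one in $\SF_{2d}^0$ belongs to $\SF_d^0$. A perturbation in $\SF_\theta^0$ changes neither the upper nor the lower limit of $\la^\theta n(\la,\Kb)$.

If $\rho\ge0$ and $\Gamma=\rho^{1/2}\g:H^1(\Om)\to L_2(\Si)$ is bounded, then $\Sb[\rho]=\Gamma^*\Gamma$ has the same nonzero spectrum as $\Gamma\Gamma^*$. In particular, $\nb^{\sup}(\rho)<\infty$ means that $\Gamma\in\SF_{2d}$. For $E\subset\Si$ we write $\g_Eu=(\g u)|_E$.

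When \eqref{ratio} is bounded, $n_+(\la,\rho)$ is the largest dimension of a subspace on which it exceeds $\la$. Hence $n_+$ is monotone in $\rho$. Also, replacing $\ab$ by a form within a factor $1\pm\e$ of it changes $\nb_\pm^{\sup}$ and $\nb_\pm^{\inf}$ by a factor $1+O(\e)$.

\section{Some geometry considerations}\label{geom}

\subsection{Visibility and traces}
For $x\in\Si$, let
\[
\Pi(x)=\{y:\langle y-x,\nu(x)\rangle<0\},\qquad V(x)=\{y:(x,y]\subset\Om\}
\]
be the inner half-space and the set visible from $x$. With $B=B(x,r)$, put
\[
\delta(x,r)=r^{-d-1}\Big(|B\cap(V(x)\triangle\Pi(x))|+|B\cap(\Om\triangle\Pi(x))|+\int_{B\cap\Om}|\aF-\aF_b(x)|\,dy\Big).
\]
The set $\{(x,y):(x,y]\subset\Om\}$ is of type $G_\delta$, so $\delta$ is measurable.

We need three facts from geometric measure theory.
\begin{enumerate}
\item[(G1)] Up to a null set, $\Si$ is a countable union of compact subsets of $C^1$ hypersurfaces, with $\nu$ normal to them. For $x\in\Si$, the sets $(\Om-x)/r$ converge locally in measure to $\Pi(x)-x$ \cite[Theorem 3.59]{AFP}.
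\item[(G2)] Almost every line in a given direction meets $\partial\Om$ in a finite set \cite[2.10.25]{Fed}.
\item[(G3)] A bounded function in $W^{1,1}(\Om)$, extended by zero, belongs to $BV(\R^{d+1})$. It therefore has an approximate limit from the side $\Pi(x)$ at $\mu$-almost every $x$ \cite[Prop.~4.4, Theorem 3.77]{AFP}.
\end{enumerate}

\begin{lem}\label{rays}
For $\mu$-almost every $x$, $\delta(x,r)\to0$ as $r\to0$. If $u\in H^1(\Om)$, then for $\mu$-almost every $x$ the trace $\g u(x)$ exists, is finite, and satisfies
\begin{equation}\label{ray}
\g u(x)=u(x+r\theta)-\int_0^r\langle\nabla u(x+s\theta),\theta\rangle\,ds
\end{equation}
for almost every point $x+r\theta\in V(x)$, where $|\theta|=1$.
\end{lem}

\begin{proof}
Fix $\theta$. Almost every line $l$ parallel to $\theta$ has two properties. First, $l\cap\partial\Om$ is finite. Second, $\nabla u\in L_2(l\cap\Om)$, and on $l\cap\Om$ the function $u$ agrees almost everywhere with a locally absolutely continuous function with derivative $\langle\nabla u,\theta\rangle$. By the area formula, a set $E\subset\Si$ whose projection to $\theta^\perp$ is null satisfies $\int_E|\langle\theta,\nu\rangle|\,d\mu=0$. So by Fubini's theorem, for $\mu$-almost every $x$, almost every line through $x$ has both properties. Fix such a point $x$.

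Almost every ray from $x$ has an initial open segment lying either in $\Om$ or outside $\overline\Om$. Hence $\one_\Om(x+rz)$ and $\one_{V(x)}(x+rz)$ have the same limit as $r\to0$, for almost every $z$. By (G1) this limit is $\one_{\Pi(x)}(x+z)$. Dominated convergence and \eqref{bv} give $\delta(x,r)\to0$.

For almost every inward direction $\theta$, the right-hand side of \eqref{ray} equals a finite number $g(\theta)$ for almost every admissible $r$. Thus, along any sequence $r_j\to0$, we have $u(x+r_jz)\to g(z/|z|)$ for almost every inward $z$. By (G3) applied to $\arctan u$, for almost every $x$ the function $g$ is constant almost everywhere. This constant is the approximate limit of $u$.
\end{proof}

Traces along lines in general domains are also studied in \cite{EGMV}.

\subsection{Regular sets}
\begin{defin}
A compact set $K\subset\Si$ is \emph{regular} if
\begin{enumerate}
\item[(R1)] for every $\e>0$ it is a finite union of disjoint compact sets of diameter less than $\e$, each lying in a $C^1$ hypersurface;
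\item[(R2)] $\aF_b$ is defined and continuous on $K$;
\item[(R3)] $\delta_K(r):=\sup_{x\in K}\delta(x,r)\to0$ as $r\to0$.
\end{enumerate}
\end{defin}

\begin{lem}\label{exhaust}
For every measurable $E\subset\Si$ and $\e>0$ there is a regular set $K\subset E$ with $\mu(E\setminus K)<\e$.
\end{lem}

\begin{proof}
For each $j$, choose a countable dense set of numbers $c$ with $\mu\{x_j=c\}=0$, and remove all these hyperplanes from $E$. By (G1) and inner regularity, what remains contains a compact set of almost full measure that satisfies (R1). Lusin's theorem gives (R2). Egorov's theorem along $r=2^{-j}$ gives (R3), because $\delta(x,r)\le2^{d+1}\delta(x,2^{-j})$ for $2^{-j-1}<r\le2^{-j}$.
\end{proof}

By (R1), a regular set satisfies $\mu(K\cap B(y,r))\le Cr^d$ for all balls. Also, for $0<\ell<1$ it can be divided into at most $C\ell^{-d}$ measurable cells of diameter at most $\ell$. The rest of this section uses only these two properties.

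\begin{lem}\label{schur}
As operators from $L_2(\R^{d+1})$ to $L_2(K)$, the kernels
\[
|x-y|^{-d}\one_{|x-y|<r}\qquad\text{and}\qquad|x-y|^{-d-1}\one_{|x-y|>r}
\]
have norms at most $Cr^{1/2}$ and $Cr^{-1/2}$, respectively.
\end{lem}

\begin{proof}
The kernel $\one_{\tau\le|x-y|<2\tau}$ has integral at most $C\tau^{d+1}$ in $y$ and at most $C\tau^d$ in $x$. By the Schur test its norm is at most $C\tau^{d+1/2}$. Sum over dyadic $\tau$.
\end{proof}

Let $\Pb$ be the orthogonal projection in $L_2(K)$ onto the functions that are constant on each cell. On $K\times K$ consider the measure
\[
\varpi=\sum_Q\mu(Q)^{-1}\,\mu|_Q\otimes\mu|_Q ,
\]
the sum being over cells of positive measure. Define $\Db:L_2(K)\to L_2(\varpi)$ by $\Db f(x,x')=f(x)-f(x')$. Then $\|\Db f\|^2=2\|(1-\Pb)f\|^2$. So every bounded operator $\Kb$ into $L_2(K)$ satisfies
\begin{equation}\label{cells}
n(\la,\Kb)\le C\ell^{-d}+n(\la,\Db\Kb).
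\end{equation}
The measure $\varpi$ is carried by pairs with $|x-x'|\le\ell$, and both its marginals equal $\mu|_K$. Therefore Lemma \ref{schur} also applies to operators into $L_2(\varpi)$ whose kernels are dominated by the functions in that lemma, centred at $x$ or at $x'$.

\section{Approximation of the P-S operator}\label{approx}
In this section and the next, $K$ is a regular set on which $\aF_b$ equals a constant matrix $A$. Condition \eqref{bv} is used only at points of $K$.

\subsection{The potential}
Put $|z|_A=\langle A^{-1}z,z\rangle^{1/2}$ and $c_A=2|S^d|^{-1}(\det A)^{-1/2}$. Let
\[
G(z)=\frac{c_A}{d-1}\,|z|_A^{1-d}\quad(d\ge2),\qquad G(z)=-c_A\log|z|_A\quad(d=1).
\]
This is twice the fundamental solution of $-\operatorname{div}A\nabla$. Its flux is radial:
\[
F(z):=-A\nabla G(z)=|z|^{-d}p(\theta)\theta,\qquad \theta=z/|z|,\quad p(\theta)=c_A|\theta|_A^{-d-1}.
\]
The function $p$ is smooth, positive and even, and its integral over every hemisphere is $1$.

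By Lemma \ref{schur}, the potential $\Gb_Kf=\int_KG(\cdot-x)f(x)\,d\mu(x)$ defines a bounded operator $L_2(K)\to H^1(\Om)$. With $\bF=\aF A^{-1}$, its adjoint is
\begin{equation}\label{adjoint}
\Gb_K^*u(x)=-\int_\Om\langle\bF(y)F(y-x),\nabla u(y)\rangle\,dy+\Zb u(x),
\end{equation}
where $\Zb u(x)=\int_\Om G(y-x)u(y)\,dy$. Since
\[
|G(y-x)-G(y-x')|\le C|x-x'|\big(|y-x|^{-d}+|y-x'|^{-d}\big),
\]
Lemma \ref{schur} gives
\begin{equation}\label{Z}
\|\Db\Zb\|\le C\ell .
\end{equation}

The following statement is the main step of the paper.

\begin{prop}\label{param}
We have $\g_K\in\SF_{2d}$ and $\g_K-\Gb_K^*\in\SF^0_{2d}$.
\end{prop}

\subsection{Averaging over visible rays}
We use a form of Sobolev's integral representation. For a bounded function $\phi$ of compact support, define a vector field by
\[
J_x[\phi](x+s\theta)=s^{-d}\theta\int_s^\infty\phi(x+r\theta)r^d\,dr .
\]
If $\phi$ vanishes outside $V(x)$ and $\int\phi=1$, then integrating \eqref{ray} against $\phi$ gives
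\begin{equation}\label{repr}
\g u(x)=\int_\Om\phi u\,dy-\int_\Om\langle J_x[\phi],\nabla u\rangle\,dy .
\end{equation}
For almost every $x\in K$ the last integral converges absolutely, by Lemma \ref{schur}. If $|\phi|\le t^{-d-1}\one_{B(x,2t)}$, then
\begin{equation}\label{Jest}
|J_x[\phi](y)|\le C\,\frac{\one_{B(x,2t)}(y)}{|y-x|^{d}},\qquad
\int_{|y-x|>r}|J_x[\phi]|^2dy\le Ctr^{-d}\|\phi\|_{L_1}.
\end{equation}
For the second bound, note that $\Phi(\theta)=\int_0^\infty|\phi(x+s\theta)|s^d\,ds$ is bounded and has integral $\|\phi\|_{L_1}$ over the sphere.

Fix $\psi\in C_0^\infty(\frac12,1)$ with $\psi\ge0$ and $\int\psi(r)r^d\,dr=1$. Put $\chi(s)=\int_s^\infty\psi(r)r^d\,dr$, so that $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. For a scale $t>0$, let
\[
\phi_x(x+r\theta)=t^{-d-1}\psi(r/t)p(\theta),\qquad F_t(z)=\chi(|z|/t)F(z).
\]
Then $|\phi_x|+t|\nabla\phi_x|\le Ct^{-d-1}$, and
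\begin{equation}\label{model}
\int_{\Pi(x)}\phi_x=1,\qquad J_x[\one_{\Pi(x)}\phi_x]=\one_{\Pi(x)}F_t(\cdot-x).
\end{equation}

Now let $x,x'\in K$ with $|x-x'|\le\ell\le t/8$. Put $Y=V(x)\cap V(x')$ and $m=\int_Y\phi_x$. Let $\xi$ be either of the two points. Within $B(\xi,t)$, each of the sets $V(x)$, $V(x')$, $\Pi(\xi)$ differs from $\Om$ by a set of measure at most $C\delta_K(2t)t^{d+1}$. Hence $|m-1|\le C\delta_K(2t)$. For small $t$ we therefore have $m\ge\frac12$ and
\begin{equation}\label{close}
\big\|(m^{-1}\one_Y-\one_{\Pi(\xi)})\phi_\xi\big\|_{L_1}\le C\delta_K(2t).
\end{equation}
Apply \eqref{repr} at both points with the same density $\phi=m^{-1}\one_Y\phi_x$, and subtract. For $\varpi$-almost every pair,
\begin{equation}\label{two}
\g u(x)-\g u(x')=-\int_\Om\langle J_x[\phi]-J_{x'}[\phi],\nabla u\rangle\,dy .
\end{equation}

\subsection{Proof of Proposition \ref{param}}
Take $x'=x$ and a fixed small $t$. Then \eqref{repr}, \eqref{Jest} and Lemma \ref{schur} show that $\g_K$ is bounded. Next, \eqref{two} with $t=8\ell$ gives $\|\Db\g_K\|\le C\ell^{1/2}$ for small $\ell$. By \eqref{cells}, $\g_K\in\SF_{2d}$.

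For the second assertion, combine \eqref{adjoint} and \eqref{two}:
\[
\Db(\g_K-\Gb_K^*)u=\int_\Om\langle q_x-q_{x'}+q'+q'',\nabla u\rangle\,dy-\Db\Zb u ,
\]
where
\begin{align*}
q_\xi&=\bF F_t(\cdot-\xi)-J_\xi[m^{-1}\one_Y\phi_\xi],\qquad \xi=x,x',\\
q'&=J_{x'}[m^{-1}\one_Y(\phi_x-\phi_{x'})],\\
q''&=\bF\big((F-F_t)(\cdot-x)-(F-F_t)(\cdot-x')\big).
\end{align*}
We have $|\phi_x-\phi_{x'}|\le C\ell t^{-d-2}$ and $|\nabla(F-F_t)(z)|\le C|z|^{-d-1}\one_{|z|>t/2}$. Hence
\[
|q'(y)|\le C\,\frac{\ell}{t}\,\frac{\one_{|y-x'|<2t}}{|y-x'|^d},\qquad
|q''(y)|\le C\ell\,\frac{\one_{|y-x|>t/4}}{|y-x|^{d+1}} .
\]
By Lemma \ref{schur}, these two kernels define operators of norm at most $C\ell t^{-1/2}$.

Since $|q_\xi(y)|\le C|y-\xi|^{-d}$, the part of $q_\xi$ with $|y-\xi|\le r$ has norm at most $Cr^{1/2}$. For the remaining part, \eqref{model} gives
\[
q_\xi=(\bF-\one_{\Pi(\xi)}I)F_t(\cdot-\xi)-J_\xi\big[(m^{-1}\one_Y-\one_{\Pi(\xi)})\phi_\xi\big].
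\]
Use the definition of $\delta$ for the first term, and \eqref{Jest}, \eqref{close} for the second. For $r\le t$ we obtain
\[
\int_{\Om\setminus B(\xi,r)}|q_\xi|^2dy\le C\delta_K(2t)\,t^{d+1}r^{-2d}.
\]
Together with \eqref{Z}, this shows that $\Db(\g_K-\Gb_K^*)=\Kb_1+\Kb_2$, where
\[
\|\Kb_1\|\le C\big(r^{1/2}+\ell t^{-1/2}+\ell\big),\qquad
\|\Kb_2\|_{HS}^2\le C\delta_K(2t)\,t^{d+1}r^{-2d}.
\]
Here $C$ does not depend on $r,\ell,t$.

Fix $L\ge1$ and $M\ge8$, and choose
\[
r=\la^2/M,\qquad \ell=L\la^2,\qquad t=ML^2\la^2 .
\]
Then $\|\Kb_1\|\le C(2M^{-1/2}\la+L\la^2)$. This is at most $\la/2$ if $M$ is large and $\la$ is small. By (R3), $\|\Kb_2\|_{HS}^2=o(\la^{2-2d})$, so $n(\la/2,\Kb_2)=o(\la^{-2d})$. Now \eqref{cells} yields
\[
\limsup_{\la\to0}\la^{2d}n(\la,\g_K-\Gb_K^*)\le CL^{-d}.
\]
Since $L$ is arbitrary, the proposition follows. \qed

\medskip
This argument combines two classical devices: piecewise constant approximation, due to Birman and Solomyak \cite{BSq}, and the splitting into a part of small norm and a Hilbert--Schmidt part, as in Cwikel \cite{Cw}.

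\begin{cor}\label{layer}
Let $\mathbf V_K$ be the integral operator in $L_2(K)$ with kernel $G(x-x')$. Then $\g_K\g_K^*-\mathbf V_K\in\SF_d^0$.
\end{cor}

\begin{proof}
For bounded $f$ the potential $\Gb_Kf$ is continuous in $\R^{d+1}$. So $\g_K\Gb_K=\mathbf V_K$ by density. The difference $\g_K(\g_K^*-\Gb_K)$ is a product of operators in $\SF_{2d}$ and $\SF_{2d}^0$.
\end{proof}

\section{Asymptotic orthogonality}\label{orth}
The weight $\rho'$ in the next statement may be supported on the worst part of the boundary, arbitrarily close to $K$.

\begin{prop}\label{orthprop}
Let $\rho'\ge0$ vanish on $K$, and suppose that $\Gamma=(\rho')^{1/2}\g\in\SF_{2d}$. Then $\Gamma\g_K^*\in\SF_d^0$.
\end{prop}

\begin{proof}
By Proposition \ref{param} it is enough to show that $\Gamma\Gb_K\in\SF_d^0$. Note that $\rho'\in L_1(\Si)$, because $1\in H^1(\Om)$.

Fix a unit vector $e$. For $0<r<1$ define the smooth function
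\[
G_r(z)=G(z)-\big(G(z)-G(re)\big)\chi(|z|/r).
\]
It satisfies
\begin{gather*}
|G-G_r|+|\nabla(G-G_r)|\le C|z|^{-d}\one_{|z|<r},\\
|\nabla^jG_r|\le C|z|^{1-d-j}\one_{|z|>r/2},\qquad j=1,2 .
\end{gather*}
Fix $\eta\in(0,\frac12)$ and put $r=\eta^2\la$, $\ell=\la/\eta$, $t=\la/\eta^4$. Write $\Gb_K=\Gb^{(1)}+\Gb^{(2)}+\Gb^{(3)}$, the three potentials having kernels $G-G_r$, $G_r-G_t$ and $G_t$.

By Lemma \ref{schur}, $\|\Gb^{(1)}\|\le Cr^{1/2}$. Estimating as for $q''$ and $\Db\Zb$ above, we get
\[
\|\Gb^{(3)}(1-\Pb)\|\le\|\Db(\Gb^{(3)})^*\|\le C(\ell t^{-1/2}+\ell).
\]
So $\mathbf R=\Gb^{(1)}+\Gb^{(3)}(1-\Pb)$ has norm at most $C\eta\la^{1/2}$ for small $\la$. Since $\Gamma\in\SF_{2d}$, it follows that
\[
n(\la/2,\Gamma\mathbf R)\le C\eta^{2d}\la^{-d}.
\]
The operator $\Gamma\Gb^{(3)}\Pb$ has rank at most $C\eta^d\la^{-d}$.

Finally, $G_r-G_t$ is supported in $|z|\le t$ and bounded by $Ctr^{-d}$. Hence
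\[
\|\Gamma\Gb^{(2)}\|_{HS}^2\le Ct^{d+2}r^{-2d}\int_{\operatorname{dist}(x,K)\le t}\rho'\,d\mu=o(\la^{2-d}),
\]
because $K$ is compact and $\rho'$ is integrable and vanishes on $K$. So $n(\la/2,\Gamma\Gb^{(2)})=o(\la^{-d})$.

Adding the three bounds gives $\limsup\la^dn(\la,\Gamma\Gb_K)\le C\eta^d$, and $\eta$ is arbitrary.
\end{proof}

\section{Conclusion of the proof}

\subsection{Weights on a regular set}
\begin{prop}\label{onK}
Let $K$ be any regular set. Let $\rho\ge0$ be bounded and vanish outside $K$. Let $\rho'\ge0$ vanish on $K$, with $\nb^{\sup}(\rho')<\infty$. Then
\[
\nb(\rho)=W(\rho),\qquad \nb^{\sup}(\rho+\rho')=W(\rho)+\nb^{\sup}(\rho'),\qquad \nb_+(\rho-\rho')=W(\rho).
\]
\end{prop}

\begin{proof}
\emph{Freezing the coefficients.} Fix $\e>0$. By (R1) and (R2), $K$ is a union of disjoint compact sets $K_1,\dots,K_N$ with two properties. Each $K_i$ lies in a $C^1$ graph, and hence in the boundary of some bounded $C^1$ domain $\Om_i$. On $K_i$ we have $|\aF_b-A_i|\le\e$, where $A_i$ is one of the values of $\aF_b$.

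Choose disjoint neighbourhoods $U_i$ of the sets $K_i$. Put $\tilde\aF(y)=A_i$ if $y\in U_i\cap\Om$ and $|\aF(y)-A_i|\le2\e$, and put $\tilde\aF(y)=\aF(y)$ otherwise. Then $|\tilde\aF-\aF|\le2\e$. Moreover,
\[
|\tilde\aF(y)-A_i|\le2|\aF(y)-\aF_b(x)|\qquad\text{for }x\in K_i,\ y\in U_i\cap\Om .
\]
So $K_i$ is regular for $\tilde\aF$, with boundary value $A_i$. Passing from $\aF$ to $\tilde\aF$ changes every quantity in the statement by a factor $1+O(\e)$. We may therefore assume that $\aF_b=A_i$ on $K_i$.

\emph{One piece.} Let $\Gamma_i=\rho^{1/2}\g_{K_i}$. By Corollary \ref{layer},
\[
\Gamma_i\Gamma_i^*-\rho^{1/2}\mathbf V_{K_i}\rho^{1/2}\in\SF_d^0 .
\]
The set $K_i$ is also regular for the $C^1$ domain $\Om_i$ with the constant matrix $A_i$, and $\mathbf V_{K_i}$ is the same operator for both domains. The two normals agree up to sign almost everywhere on $K_i$. Hence Theorem \ref{agr} for $\Om_i$ gives
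\[
\la^dn(\la,\Gamma_i\Gamma_i^*)\to W(\rho\one_{K_i}).
\]

\emph{Summation.} Let $\Gamma_0=(\rho')^{1/2}\g$. The operator $\Sb[\rho+\rho']=\sum_{i=0}^N\Gamma_i^*\Gamma_i$ has the same nonzero spectrum as the block matrix $(\Gamma_i\Gamma_j^*)_{i,j=0}^N$. By Proposition \ref{orthprop}, its off-diagonal blocks belong to $\SF_d^0$. This proves the second formula and, with $\rho'=0$, the first.

\emph{Opposite signs.} Let $\Gamma=\rho^{1/2}\g_K$, so that $\Gamma_0\Gamma^*\in\SF_d^0$. Fix $\eta\in(0,1)$. The spectral subspace of $\Gamma\Gamma^*$ for $(\la,\infty)$ has dimension $n(\la,\rho)$. It contains a subspace of codimension $o(\la^{-d})$ on which $\|\Gamma_0\Gamma^*f\|\le\eta\la\|f\|$. For $f\ne0$ in that subspace, $u=\Gamma^*f$ satisfies $\ab[u]>\la\|f\|^2$ and $\|\Gamma u\|^2>\la\,\ab[u]$. Therefore
\[
\|\Gamma u\|^2-\|\Gamma_0u\|^2>(1-\eta^2)\la\,\ab[u].
\]
This gives $\nb_+^{\inf}(\rho-\rho')\ge(1-\eta^2)^dW(\rho)$. The bound $\nb_+^{\sup}(\rho-\rho')\le W(\rho)$ follows from monotonicity.
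\end{proof}

\subsection{Proof of Theorem \ref{single}}
Let $\rho\ge0$, and let $K$ be a regular set on which $\rho$ is bounded. By Proposition \ref{onK},
\begin{equation}\label{split}
\nb^{\inf}(\rho)\ge W(\rho\one_K),\qquad
\nb^{\sup}(\rho)=W(\rho\one_K)+\nb^{\sup}(\rho\one_{\Si\setminus K}).
\end{equation}
If the last term is infinite, the equality follows from monotonicity.

Choose sets $E_j$ with $\mu(E_j)\to0$ and $\nb^{\sup}(\rho\one_{E_j})\to\eF(\rho)$. By Lemma \ref{exhaust} there are regular sets $K_j\subset\Si\setminus E_j$, with $\rho$ bounded on each, such that $\mu(\Si\setminus K_j)\to0$. Then $W(\rho\one_{K_j})\to W(\rho)$. Also $\nb^{\sup}(\rho\one_{\Si\setminus K_j})\to\eF(\rho)$, by monotonicity and the definition of $\eF$. Passing to the limit in \eqref{split} proves both relations of the theorem.

If $\eF(\rho)=0$, then \eqref{split} shows that $\nb^{\sup}(\rho)<\infty$, so \eqref{weyl} holds. Conversely, \eqref{weyl} forces $\eF(\rho)=0$.

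Now let $\rho$ be real with $\eF(|\rho|)=0$. Then \eqref{weyl} holds for $\rho_+$ and $\rho_-$, and so $\nb_+^{\sup}(\rho)\le W_+(\rho)$. Let $K\subset\{\rho>0\}$ be a regular set on which $\rho$ is bounded. Since $\rho\ge\rho\one_K-\rho_-$, Proposition \ref{onK} gives $\nb_+^{\inf}(\rho)\ge W(\rho\one_K)$. Exhausting $\{\rho>0\}$ by such sets, we get $\nb_+(\rho)=W_+(\rho)$. The same argument applies to $-\rho$. \qed

\subsection{Proof of Theorem \ref{main}}
Clearly (i) implies (ii).

Assume (ii), and suppose that $\eF(|\rho|)>c>0$ for some $\rho\in\Xc$. The norm of $\Xc$ is absolutely continuous. So there are sets $E_j$ with $\nb^{\sup}(|\rho|\one_{E_j})>c$ and $\|\rho\one_{E_j}\|_\Xc<2^{-j}$. The weight $\rho^*=\sum_jj|\rho|\one_{E_j}$ belongs to $\Xc$, and $\nb^{\sup}(\rho^*)\ge cj^d$ for all $j$. This contradicts (ii). Hence $\eF(|\rho|)=0$, and Theorem \ref{single} gives (i).

Let $d\ge2$ and $q=2d/(d-1)$. Under (ii), $\rho(\g u)^2$ is integrable for all $\rho\in L_d(\Si)$ and $u\in H^1(\Om)$. By duality, $\g u\in L_q(\Si)$. Since $\g$ is bounded into $L_2(\Si)$, the closed graph theorem gives (iii).

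For the converse we use the abstract Cwikel--Lieb--Rozenblum inequality, see \cite{LS} and \cite[Theorem 2.1]{FLS}. It concerns a closed, densely defined, nonnegative form $\mathbf t$ in $L_2(\Si)$ that does not increase under the maps $f\mapsto|f|$ and $f\mapsto\min(f,1)$. If $\|f\|_{L_q}^2\le C\,\mathbf t[f]$, then for $V\ge0$ the form $\mathbf t[f]-\int Vf^2d\mu$ has at most $C'\int V^d\,d\mu$ negative eigenvalues.

Assume (iii), and put $\mathbf t[f]=\min\{\ab[u]:\g u=f\}$ on $\g H^1(\Om)$. This domain contains the restrictions of smooth functions, so it is dense. The form is closed, because its domain is isometric to $(\ker\g)^\perp$ and $\g$ is bounded. Both maps above commute with $\g$ and do not increase $\ab$. Hence $n(\la,\rho)\le C'\la^{-d}\int\rho^d\,d\mu$ for $\rho\ge0$, which gives (ii). \qed

\subsection{Proof of Corollary \ref{ext}}
Let $U\in H^1(\R^{d+1})$ be the extension of $u$. Almost every point with respect to $\Hc^d$ is a Lebesgue point of $U$, so $\g u$ agrees $\mu$-almost everywhere with the precise representative of $U$.

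For $d\ge2$, the bound $\mu(B(x,r))\le Cr^d$ implies Adams's inequality $\|U\|_{L_{2d/(d-1)}(\mu)}\le C\|U\|_{H^1}$, see \cite[Theorem 7.2.2]{AH}. This gives (iii).

For $d=1$ the measure $\mu$ is Ahlfors regular. By \cite[Theorem 2.3]{RS}, the ratio $\int\rho U^2d\mu/\|U\|_{H^1}^2$, for $U$ supported in a fixed ball, has counting function at most $C\|\rho\|_{L\log L}\,\la^{-1}$. This gives (ii). \qed

\begin{rem}
Suppose that $\Hc^d(\partial\Om\setminus\Si)=0$ and $\eF(1)=0$. Then the zero order term in \eqref{problem} can be removed. Let $N(\sigma)$ be the classical Steklov counting function, defined by the form $\ab_0[u]=\int_\Om\langle\aF\nabla u,\nabla u\rangle\,dy$. Clearly $N(\sigma)\ge n(1/\sigma,1)$. Integrating \eqref{ray} over the lines of one generic direction gives Maz'ya's inequality $\|u\|^2\le C(\ab_0[u]+\|\g u\|^2)$. Hence
\[
\ab_0[u]+\e\|u\|^2\le(1+C\e)\,\ab_0[u]+C\e\|\g u\|^2 .
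\]
Theorem \ref{single} applies to the form on the left, since it is $\e$ times the form \eqref{ratio} for the matrix $\aF/\e$, and vanishing of the excess does not depend on the matrix. Letting $\e\to0$ gives $N(\sigma)\sim W(1)\sigma^d$. For the Laplacian, with $\omega_d$ the volume of the unit ball in $\R^d$, this reads
\[
N(\sigma)\sim(2\pi)^{-d}\omega_d\,\Hc^d(\partial\Om)\,\sigma^d .
\]
\end{rem}

\section{Sharpness of the conditions}\label{sharp}

\subsection{Proof of Theorem \ref{cusp}}
For $T=2^{-j}$, $j\ge1$, divide the layer $T<s<2T$ of $\Om$ into $T^{-k}$ cells, using the dyadic cubes of side $T$ in the variable $z$. Each cell is an affine image of the fixed Lipschitz domain
\[
\Om_1=\{z\in(0,1)^k,\ 1<s<2,\ |y|<s^\alpha\}.
\]
The map multiplies $z$ and $s$ by $T$, and $y$ by $T^\alpha$. Its Jacobian is $J=T^{k+1+\alpha(d-k)}$, and it multiplies $d$-dimensional areas by at most $JT^{-\alpha}$.

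In the variables $(z,s,s^{-\alpha}y)$ the volume element has density $s^b$, where $b=\alpha(d-k)>1$. In these variables the derivative of $u$ in $s$ is bounded by $C|\nabla u|$. Hardy's inequality
\[
\int_0^1s^{b-2}v^2ds\le C\int_0^1s^b\big((v')^2+v^2\big)ds
\]
therefore gives
\[
\int_\Om\big(|\nabla u|^2+s^{-2}u^2\big)\le C\,\ab[u].
\]
A cell contributes at least $cJT^{-2}\|v\|_{H^1(\Om_1)}^2$ to the left-hand side, where $v$ is the pull-back of $u$. It contributes at most $JT^{-\alpha}\|v\|^2_{L_2(\partial\Om_1)}$ to $\int_\Si(\g u)^2d\mu$. The counting function for $\Om_1$ is at most $C\la^{-d}$ for all $\la>0$. Decoupling the cells, we obtain for $\alpha<2$
\[
\|\Sb[\one_{s<\tau}]\|\le C\tau^{2-\alpha},\qquad
n(\la,\one_{s<\tau})\le C\la^{-d}\sum_{T<\tau}T^{(2-\alpha)d-k}.
\]

On the other hand, restriction to the Lipschitz domain $\Om\cap\{s>\tau/2\}$ and Corollary \ref{ext} give $\nb^{\sup}(\one_E)\le C\mu(E)$ for $E\subset\Si\cap\{s\ge\tau\}$. It follows that $\Sb[1]$ is compact for $\alpha<2$. If $\alpha<2-k/d$, it also follows that $\eF(1)\le C\tau^{(2-\alpha)d-k}$ for every $\tau$, so $\eF(1)=0$.

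For the converse, fix a nonzero function $\zeta\in C_0^\infty((0,1)^k\times(1,2))$ of $(z,s)$ and transplant it to each cell. We obtain functions with disjoint supports, each satisfying
\[
\ab[u]\le CJT^{-2},\qquad \int_\Si u^2d\mu\ge cJT^{-\alpha}.
\]
If $\alpha\ge2$, infinitely many of them have ratio \eqref{ratio} bounded below, so $\Sb[1]$ is not compact. If $2-k/d\le\alpha<2$, put $\la=c'T^{2-\alpha}$ with $c'$ small. For every $\tau\ge2T$,
\[
\la^dn(\la,\one_{s<\tau})\ge(c')^dT^{(2-\alpha)d-k}\ge(c')^d .
\]
Hence $\eF(1)>0$, and the Weyl formula fails by Theorem \ref{single}. \qed

\subsection{The condition on the coefficients}
\begin{prop}
In the unit ball there is a measurable matrix $\aF$, taking only the values $I$ and $2I$, for which $\la^dn(\la,1)$ has no limit.
\end{prop}

\begin{proof}
Let $c_j=1$ for odd $j$ and $c_j=2$ for even $j$. We choose radii $0=R_0<R_1<\dots\to1$ inductively, and put $\aF=c_jI$ for $R_{j-1}\le|y|<R_j$. Let $\aF_j$ equal $\aF$ for $|y|<R_{j-1}$ and $c_jI$ elsewhere. Let $W_0$ be the Weyl coefficient for the Laplacian. By Corollary \ref{ext} there is $\la_j<1/j$, not an eigenvalue for $\aF_j$, such that
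\[
|\la_j^dn(\la_j,1)-c_j^{-d}W_0|<1/j\qquad\text{for the matrix }\aF_j .
\]

Suppose that matrices between $I$ and $2I$ converge almost everywhere. Then the corresponding solution operators $(H^1)^*\to H^1$ converge strongly. Since $\g$ is compact, the operators $\g\g^*$ converge in norm. So we can take $R_j$ so close to $1$ that $n(\la_j,1)$ is the same for all such matrices agreeing with $\aF_j$ in $|y|<R_j$. For the resulting $\aF$, both $W_0$ and $2^{-d}W_0$ are limit points of $\la^dn(\la,1)$.
\end{proof}

\subsection{The planar case}
For $d=1$ the analogue of (iii) is the inequality
\begin{equation}\label{trud}
\|(\g u)^2\|_{\exp L(\Si)}\le C\|u\|_{H^1(\Om)}^2 ,
\end{equation}
which makes \eqref{ratio} bounded for all $\rho\in L\log L$. It holds in every extension domain with $\mu(B(x,r))\le Cr$, by the exponential trace inequality \cite[Ch.~11]{Maz}. The next example shows that \eqref{trud} does not imply (i). It also shows that the lower bound on $\mu$ in Corollary \ref{ext} cannot be omitted.

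\begin{prop}
There is a planar extension domain with $\Hc^1(\partial\Om\setminus\Si)=0$ and $\mu(B(x,r))\le Cr$ for which $\Sb[1]$ is compact and $\nb^{\sup}(1)=\infty$.
\end{prop}

\begin{proof}
Let $Q_j$, $j\ge1$, be the square of side $4^{-j}$ centred at $(2^{-j},0)$. Choose integers $m_j$ with $\log m_j\ge8^j$. Divide $Q_j$ into $m_j^2$ squares of side $s_j=4^{-j}/m_j$. Let $\Om$ be the unit disc with the origin removed, and with a closed disc of radius $r_j=s_j/m_j$ removed at the centre of each small square.

The circles in $Q_j$ have total length $2\pi4^{-j}$, and at most $C\min(r,4^{-j})$ of this length lies in any ball of radius $r$. Such a ball meets a bounded number of the squares with $4^{-j}>r$. Hence $\mu(B(x,r))\le Cr$. Each hole can be filled in from the surrounding annulus of double radius, with a scale-invariant bound for the Dirichlet integral. Since a point is removable for $H^1$, $\Om$ is an extension domain. By \eqref{trud}, $\Sb[1]$ is the norm limit of the compact operators $\Sb[\one_{|x|>\tau}]$.

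Around each hole in $Q_j$, take the function that decreases logarithmically from $1$ at radius $r_j$ to $0$ at radius $s_j/2$. It has $\ab[u]\le C/\log m_j$ and $\int_\Si u^2d\mu=2\pi r_j$. With $\la_j=cr_j\log m_j\to0$ and $c$ small, we get
\[
\la_jn(\la_j,1)\ge\la_jm_j^2=c\,4^{-j}\log m_j\to\infty. \qedhere
\]
\end{proof}

\appendix
\section{Layer potentials on a Lipschitz surface}
Let $\Om$ be a bounded Lipschitz domain and $\aF=I$. Let $R=G/2$ be the fundamental solution of $-\Delta$. Let $\mathscr S$ and $\mathscr D$ be the single and double layer operators in $L_2(\Si)$, with kernels $R(x-y)$ and $\partial_{\nu(y)}R(x-y)$. The operator $\mathscr D$ is bounded \cite{CMM}, but in general it is not compact. Appendix A of \cite{R} asks whether the singular numbers of $\mathscr D\mathscr S$ nevertheless decay faster than those of $\mathscr S$. They do.

\begin{prop}
The operators $\g\g^*-2\mathscr S$ and $\mathscr D\mathscr S$ have singular numbers $s_j=o(j^{-1/d})$.
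\end{prop}

\begin{proof}
For $u\in H^1(\Om)$, the functional $U\mapsto\ab[u,U|_\Om]$ is an element of $H^{-1}(\R^{d+1})$ supported in $\overline\Om$. Its convolution with $G$, restricted to $\Om$, defines a bounded operator $u\mapsto\mathbf Bu$ in $H^1(\Om)$. For every measurable $E\subset\Si$ we have $\Gb_E=\mathbf B\g_E^*$.

Let $K$ be a regular set. On $L_2(K)$ the operator $\g^*-\Gb_\Si$ belongs to $\SF_{2d}^0$, by Proposition \ref{param}. On $L_2(\Si\setminus K)$ it equals $(1-\mathbf B)\g_{\Si\setminus K}^*$. By Corollary \ref{ext},
\[
\limsup_{\la\to0}\la^{2d}n(\la,\g^*-\Gb_\Si)\le C\mu(\Si\setminus K).
\]
Lemma \ref{exhaust} now gives $\g^*-\Gb_\Si\in\SF_{2d}^0$. Since $\g\in\SF_{2d}$ and $\g\Gb_\Si=2\mathscr S$, the first assertion follows.

Green's formula and \eqref{adjoint} give $\Gb_\Si^*=\g+2\mathscr D\g+\Zb$. By \eqref{cells} and \eqref{Z}, which apply with $K=\Si$, we have $\Zb\in\SF_d\subset\SF_{2d}^0$. Hence $\mathscr D\g\in\SF_{2d}^0$, and $2\mathscr D\mathscr S=(\mathscr D\g)\Gb_\Si\in\SF_d^0$.
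\end{proof}

\end{document}
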